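\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bbP}{\mathbb P_p}
\newcommand{\bbE}{\mathbb E_p}
\newcommand{\cI}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\newcommand{\cl}[1]{\langle#1\rangle}
\newcommand{\tl}{\tau_{\mathrm{loc}}}
\newcommand{\bT}{\bar\Theta}

\title{Bootstrap percolation up to a constant factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the infection time of two-neighbour and Frob\"ose bootstrap percolation on the square lattice up to a constant factor. If sites are initially infected with probability $p\to0$, then with high probability the origin is infected at a time of order
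\[\frac{1}{p^{1+\lambda_4}\sqrt{\log(1/p)}}\exp\left(\frac{\lambda_1}{p}-\frac{\lambda_2}{\sqrt p}+\frac{\lambda_3}{\sqrt[4]p}\right),\]
with explicit constants. The best previous estimate, due to Hartarsky and Teixeira, gave two terms of the exponent with an error $p^{-1/3+o(1)}$. We also show that the critical window in a square of side $\ell$ has width of order $\log^{-2}\ell$, answering a question of Gravner and Holroyd, and that the local models are slower than the original ones by a factor of order exactly $\sqrt{\log(1/p)}$. The proof rests on an explicit difference operator governing the growth of a droplet, for which we construct sub- and supersolutions.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background}
Bootstrap percolation \cite{CLR} is one of the simplest models of metastability. Each site of $\mathbb Z^2$ is initially infected independently with probability $p$, and infections are permanent. In the \emph{two-neighbour} model, a site becomes infected once two of its neighbours are. In the \emph{Frob\"ose} model \cite{Fro}, it becomes infected once the three other corners of a unit square containing it are. We write $\tau$ for the time at which the origin is infected.

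For the two-neighbour model, van Enter \cite{vE} proved that $\tau$ is almost surely finite, and Aizenman and Lebowitz \cite{AL} showed that $\log\tau$ has order $1/p$. Holroyd \cite{Hol} obtained $p\log\tau\to\lambda_1=\pi^2/18$. The correction to $\log\tau$ was shown to be of order $p^{-1/2}$ through the work of Gravner and Holroyd \cite{GH}, Gravner, Holroyd and Morris \cite{GHM}, and Hartarsky and Morris \cite{HM}. The most precise result so far is due to Hartarsky and Teixeira \cite{HT}: with high probability,
\begin{equation}\label{eq:HT}
\log\tau=\frac{\lambda_1}{p}-\frac{\lambda_2}{\sqrt p}+O\left(\frac{\log^2(1/p)}{\sqrt[3]p}\right).
\end{equation}
They proved this for the Frob\"ose model, with $\lambda_1=\pi^2/6$ and $\lambda_2=\pi\sqrt{2+\sqrt2}$. For the two-neighbour model they gave the details of the upper bound. Their method is to compare each model with a \emph{local} version \cite{GH09}, in which only one droplet grows.

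The next term remained open. Heuristics in \cite[Section 8.1]{HT} suggested the order $p^{-1/4}$. On the other hand, the numerical study \cite{HT2} pointed to $p^{-1/5}$, possibly as the last divergent term.

\subsection{Results}
\subsubsection{Sharp asymptotics}
We identify all divergent terms of $\log\tau$ for both models. Set $\kappa=2+\sqrt2$ and
\[\Pi=\Pi(p)=p^{-\lambda_4}\exp\left(\frac{\lambda_1}{p}-\frac{\lambda_2}{\sqrt p}+\frac{\lambda_3}{\sqrt[4]p}\right),\]
with the following constants, where $\mathrm B$ is the beta function and $V=1-v+v^2$.
\[\renewcommand{\arraystretch}{2.2}
\begin{array}{c|l|l}
&\text{Frob\"ose}&\text{Two-neighbour}\\\hline
\lambda_1&\pi^2/6&\pi^2/18\\
\lambda_2&\pi\sqrt\kappa\approx5.805&\displaystyle\sqrt\kappa\int_0^1\frac{\sqrt{3-v}}{V}\,dv\approx3.527\\
\lambda_3&\dfrac{\mathrm B(1/4,1/4)}{\sqrt8\,\kappa^{1/4}}\approx1.929&\displaystyle\frac1{\sqrt8\,\kappa^{1/4}}\int_0^1\sqrt{\frac{3+V}{v(1-v)V}}\,\frac{dv}{(3-v)^{1/4}}\approx1.376\\
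\lambda_4&\dfrac{70+13\sqrt2}{64}\approx1.381&\dfrac{606+97\sqrt2}{384}\approx1.935
\end{array}\]

\begin{theorem}\label{th:main}
For Frob\"ose and two-neighbour bootstrap percolation, there exists $C>0$ such that
\[\lim_{p\to0}\bbP\left(\frac{\Pi(p)}{Cp\sqrt{\log(1/p)}}\le\tau\le\frac{C\,\Pi(p)}{p\sqrt{\log(1/p)}}\right)=1.\]
\end{theorem}

Thus the exponent $1/4$ is the correct one, and two further divergent terms follow it.

\begin{remark}
For the two-neighbour model, the value $\lambda_2\approx7.0545$ printed in \cite[Theorem 1.3]{HT} is twice ours. The function $\alpha$ in the appendix of \cite{HT} is defined as $2\beta/(\beta-\bar\beta)$, whereas the proof of Lemma A.1 there gives $\beta/(\beta-\bar\beta)$. After this correction, their function $h_2$ equals our function $h$ from Section~\ref{sec:functions}.
\end{remark}

\subsubsection{Critical window}
The quantity $\Pi$ is the critical length. Let $I(\ell,p)$ be the probability that an $\ell\times\ell$ square is completely infected by the initial infections it contains.

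\begin{theorem}\label{th:box}
For both models there exists $C>0$ such that, uniformly in $p^{-6}\le\ell\le e^{2/p}$,
\[(1-o(1))\frac{\ell^2}{\ell^2+C\Pi^2}\le I(\ell,p)\le\frac{C\ell^2}{\Pi^2}.\]
\end{theorem}

Define $p_\alpha(\ell)$ by $I(\ell,p_\alpha)=\alpha$. Since $I$ is increasing in $p$ and $\log\Pi$ has derivative $-(\lambda_1+o(1))p^{-2}$, we obtain the following.

\begin{corollary}
For fixed $\alpha\in(0,1)$ we have $\log\Pi(p_\alpha(\ell))=\log\ell+O(1)$, which determines $p_\alpha(\ell)$ up to $O(\log^{-2}\ell)$. For every sufficiently small fixed $\alpha$, the width $p_{1-\alpha}(\ell)-p_\alpha(\ell)$ is of order $\log^{-2}\ell$.
\end{corollary}

This answers open problem (iv) of \cite{GH}. The upper bound of Balogh and Bollob\'as \cite{BB} on the width has an additional factor $\log\log\ell$.

\subsubsection{Locality}
Let $\tl$ be the infection time of the local model (see Section~\ref{sec:models}). Theorem 1.1 of \cite{HT} bounds $\tl/\tau$ by $\exp(\log^{O(1)}(1/p))$. We find its order.

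\begin{theorem}\label{th:local}
For both models, $p\tl/\Pi$ and its inverse are tight as $p\to0$. Hence, so are $\tl/(\tau\sqrt{\log(1/p)})$ and its inverse.
\end{theorem}

Let us describe the proofs, which use neither \eqref{eq:HT} nor the locality theorem of \cite{HT}. Local growth was previously encoded by recursions \cite{DLD,HT} that record which sides of the droplet are blocked. We replace them by a single inclusion--exclusion identity, which yields a difference operator $L$ with a positive inverse. Near square shapes, $L$ behaves like a harmonic oscillator in the difference of the two side lengths. Its ground state energy gives $\lambda_3$, and the next order of the WKB expansion gives $\lambda_4$. We make this rigorous by constructing sub- and supersolutions, a method used for other recurrences with stretched exponential asymptotics in \cite{EFW} (see also \cite{EST} for a triangular relative of the Frob\"ose model). Our supersolution has enough slack to absorb non-local growth. Consequently, successful droplets have density of order $\Pi^{-2}$.

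These droplets then grow at a speed of order $p$. This mechanism appears in the work of Balister, Bollob\'as and Smith \cite{BBS}, who expressed the time needed to fill a box in terms of an implicit critical length. Finally, the droplets themselves perform bootstrap percolation, which saves the factor $\sqrt{\log(1/p)}$. Such a last phase was identified in a nucleation and growth model by Bollob\'as, Griffiths, Morris, Rolla and Smith \cite{BGMRS}.

\subsection{Organisation}
Section~\ref{sec:prelim} contains preliminaries and Section~\ref{sec:apriori} contains a priori bounds. We introduce $L$ in Section~\ref{sec:operator} and build the test functions in Section~\ref{sec:test}. Theorem~\ref{th:box} is proved in Section~\ref{sec:nucleation}, and Theorems~\ref{th:main} and~\ref{th:local} in Section~\ref{sec:time}. Section~\ref{sec:outlook} discusses numerics and what remains open.

\section{Preliminaries}\label{sec:prelim}
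\subsection{Models}\label{sec:models}
We treat both models at once, setting $r=1$ for the Frob\"ose model and $r=2$ for the two-neighbour one. Let $A$ be the set of initial infections and let $q=-\log(1-p)$. A set is \emph{occupied} if it meets $A$, and \emph{empty} otherwise.

In the local model, one site $x\in A$ is \emph{active} at time $0$. A healthy site can be infected only if the two or three sites infecting it include an active neighbour, and it is then active at once. An infected site with an active neighbour is active at the next step. The time $\tl$ is the minimum over $x\in A$ of the infection time of the origin.

We use the Harris inequality \cite{Har} and the BK inequality \cite{BK}: increasing events are positively correlated, and their disjoint occurrence has probability at most the product of their probabilities.

\subsection{Rectangles}
Rectangles are axis-parallel, and distances are graph distances unless stated otherwise. For an $a\times b$ rectangle $R$, set
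\[\phi(R)=a+b,\qquad n(R)=\phi(R)/2,\qquad\nu(R)=1+(\phi(R)-2)/r.\]
We identify functions of $(a,b)$ with functions of rectangles. We write $S\vee T$ for the smallest rectangle containing $S\cup T$. A set $B$ \emph{fills} $R$ if $B\cap R$ eventually infects all of $R$. The event that $A$ fills $R$ is denoted by $\cI(R)$, and we then call $R$ \emph{internally filled}.

Recall the rectangles process \cite{AL,Hol}. A union of rectangles at mutual distances larger than $r$ is stable. The closure of a finite set is obtained by repeatedly replacing two rectangles $S,T$ at distance at most $r$ by $S\vee T$. Since such rectangles satisfy $\phi(S\vee T)\le\phi(S)+r\nu(T)$, we have the following standard facts.

\begin{lemma}[Rectangles process]\label{lem:rect}
Let $B$ fill $R$. Then $|B\cap R|\ge\nu(R)$. If $|R|>1$, then $R=S\vee T$ for some $S,T\subsetneq R$ which are filled by $B$ and at distance at most $r$. For $2\le m\le\phi(R)$, some $S\subset R$ with $m\le\phi(S)\le2m$ is filled by $B$.
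\end{lemma}

Let $\partial R$ be the set of sites outside $R$ within distance $r$ of it. It consists of four \emph{buffers} of $r$ lines each and, if $r=2$, four \emph{corners}. We call $R$ \emph{blocked} if $\partial R$ is empty. Let $\cl S$ be the smallest blocked rectangle containing $S$. If there is none, set $\cl S=\infty$, with $\phi(\infty)=\infty$. One obtains $\cl S$ from $S$ by \emph{local growth}, that is, by repeatedly replacing $R$ with $R\vee\{x\}$ for some $x\in A\cap\partial R$. It depends only on $A\setminus S$.

\subsection{Constants and asymptotic notation}
We write $f\lesssim g$ for $f=O(g)$, and $f\asymp g$ if also $g\lesssim f$. The positive constants $c,C$ may change from line to line. We choose a large constant $K$, then a large integer $n_0$, and then take $p$ small. Up to the end of Section~\ref{sec:test}, implicit constants do not depend on $n_0$, and depend on $K$ only when this is indicated by a subscript.

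\subsection{Traversability and entropy functions}\label{sec:functions}
For $z>0$, define the polynomials
\[D_z(X)=1-(1-e^{-z})\sum_{j=1}^re^{-(j-1)z}X^j,\qquad D_z^*(X)=(r-1)e^{-z}X\left(1-(1-e^{-z})X\right).\]
Let $e^{g(z)}$ be the positive root of $D_z$, and set
\[d=-e^gD_z'(e^g)\in[1,2],\qquad k=\left(D_z^*(e^g)/d\right)^2-g',\qquad h=\sqrt{\kappa k}.\]
For $r=1$ we have $D_z(e^gX)=1-X$, $d=1$ and $k=-g'=1/(e^z-1)$. For $r=2$, put $v=(1-e^{-z})e^g\in(0,1)$ and $V=1-v+v^2$. Then $e^{-z}=(1-v)/V$, $e^g=V/v$, $d=2-v$, and
\begin{gather}
D_z(e^gX)=(1-X)(1+(1-v)X),\qquad D_z^*(e^gX)=\frac{1-v}{v}X(1-vX),\label{eq:Dv}\\
-g'=\frac{(1-v)^2(1+v)}{v^2(2-v)},\qquad k=\frac{(1-v)^2(3-v)}{v^2(2-v)^2},\qquad-\frac{g''}{g'}=\frac{(3+V)V}{v^2(1+v)(2-v)^2}.\notag
\end{gather}
Here $v\asymp\min(1,\sqrt z)$. Moreover, $v$ is analytic in $\sqrt z$ near $z=0$ and in $e^{-z}$ near $z=\infty$. In both models,
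\begin{equation}\label{eq:lambda}
\lambda_1=\int_0^\infty g,\qquad\lambda_2=\int_0^\infty h,\qquad\lambda_3=\int_0^\infty\sqrt{\frac{g''}{8h}}.
\end{equation}
The first identity is \cite[Proposition 5]{Hol}. The others follow by changing the variable to $e^{-z}$ or $v$.

The function $g$ is positive, decreasing and convex. We have $g(z)=-\frac1r\log z+O(\sqrt z)$ as $z\to0$ and $g(z)\sim e^{-rz}$ as $z\to\infty$. The formulas above and $z\ge1-e^{-z}$ give $-zg''/g'\ge15/16$, so
\begin{equation}\label{eq:monotone}
z\mapsto z^{3/4}|g'(z)|\text{ is decreasing.}
\end{equation}

On the lattice scale, we use the following functions of $x>0$:
\begin{gather*}
\gamma(x)=g(qx),\qquad\Gamma(x)=\int_0^x\gamma,\qquad\mu(x)=\frac{x}{1+qx},\qquad P(x)=qk(qx),\\
\varrho=P+\gamma',\qquad\theta=\sqrt{\kappa P},\qquad\eps=\left(\frac{\gamma''}{2\theta^3}\right)^{1/4}.
\end{gather*}
Call a positive function $f$ \emph{regular} if $f^{(j)}=O(f\mu^{-j})$ for each $j\ge1$. Such a function changes by a bounded factor on $[x-\mu(x)/2,x+\mu(x)/2]$. By the explicit formulas, $-\gamma',\gamma'',P,\theta,\eps$ are regular. So is $\varrho$ for $r=2$, while $\varrho=0$ for $r=1$. For $x\ge1$,
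\begin{equation}\label{eq:scales}
\begin{gathered}
-\gamma'\asymp\theta^2\asymp\frac{e^{-rqx}}{\mu},\qquad\gamma''\asymp\frac{\theta^2}{\mu},\qquad\gamma=\frac1r\log\frac1{p\mu}+O(1),\\
\eps^4\asymp\frac1{\theta\mu},\qquad\eps^8\asymp\frac{e^{rqx}}{\mu},\qquad\theta+\sqrt p\lesssim\eps^4.
\end{gathered}
\end{equation}
Thus $\eps$ is small between bounded sizes and the size $n_*=\log(1/p)/(rq)$.

A strip of $m$ consecutive lines of length $b$ is \emph{traversable} if its last line is occupied and no $r$ consecutive lines are empty. Local growth crosses traversable strips, and internally filled rectangles are traversable. By \cite[Lemma 8]{Hol} for $r=2$, and trivially for $r=1$,
\begin{equation}\label{eq:trav}
(1-e^{-qb})e^{-m\gamma(b)}\le\bbP(\text{the strip is traversable})\le e^{-m\gamma(b)}.
\end{equation}

\subsection{Holroyd's bound}
We need the following estimate from \cite{Hol}, in the form given in \cite[Proposition 15 and Theorem 20]{GHM} and \cite[Proposition 2.12]{HT}.

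\begin{proposition}[Critical rectangles]\label{prop:Hol}
Fix $\delta>0$. Uniformly over $a\times b$ rectangles $R$ with $\delta/p\le a\le b\le\log(1/p)/(\delta p)$,
\[\bbP(\cI(R))\le\exp\left(-2\Gamma(a)-(b-a)\gamma(a)+o(1/p)\right).\]
\end{proposition}

\section{A priori bounds}\label{sec:apriori}
With $n=(a+b)/2$, set
\[\Psi(a,b)=4\Gamma(n)-\Gamma(a)-\Gamma(b)\ge2\Gamma(n).\]
If $\phi(T)=m$, then $j=\lceil\nu(T)\rceil\ge m/2$, so Lemma~\ref{lem:rect} gives
\begin{equation}\label{eq:crude}
\bbP(\cI(T))\le\binom{|T|}{j}p^j\le(Cmp)^{\lceil\nu(T)\rceil}.
\end{equation}
The next lemma is sharper. Its tilting step follows \cite[Lemma 3.1]{HT}.

\begin{lemma}[Internal filling]\label{lem:apriori}
Uniformly over rectangles $T$ with $n(T)\le2n_*$, as $\mu=\mu(n(T))\to\infty$,
\[\bbP(\cI(T))\le(p\mu)^{1-2/r}\exp(-\Psi(T)+o(\mu)).\]
\end{lemma}
\begin{proof}
Let $T$ have sides $a\le b$, put $m=a+b$, and fix a small $\delta>0$. Suppose first that $m\ge\delta/p$. If $ap$ is small enough depending on $\delta$, then $b\gamma(a)\ge4\Gamma(\infty)\ge\Psi(T)$ and we use \eqref{eq:trav}. Otherwise we use Proposition~\ref{prop:Hol}. Indeed, $\Psi(a,b)\le2\Gamma(a)+(b-a)\gamma(a)$, because $\partial_b\Psi=2\gamma(n)-\gamma(b)\le\gamma(a)$ by convexity.

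If $m<\delta/p$, put $p_0=\delta/m$. Every configuration in $\cI(T)$ has at least $\nu(T)$ infections, so
\[\bbP(\cI(T))\le(p/p_0)^{\nu(T)}e^{O(\delta m)}\,\mathbb P_{p_0}(\cI(T)).\]
The first case applies to $p_0$. Replacing $p_0$ by $p$ increases $\Psi(T)$ by $\frac mr\log(p_0/p)+O(\sqrt\delta m)$. As $\nu(T)=m/r+1-2/r$, we obtain the claim with error $O(\sqrt\delta\mu)+o(\mu)$. Finally, let $\delta\to0$.
\end{proof}

\begin{lemma}[Cost of merging]\label{lem:merge}
Let $R,T$ be rectangles at distance at most $r$, with $n=n(R)\le2n_*$ and $m=\phi(T)\le\phi(R)$. Put $\mu=\mu(n)$ and
\[w(R,T)=\bbP(\cI(T))\,e^{\Psi(R\vee T)-\Psi(R)}.\]
Then $w(R,T)\le(Cm/\mu)^{\lceil\nu(T)\rceil}$. Moreover, for each $\delta>0$ there exists $c>0$ such that $w(R,T)\le e^{-c\mu}$ whenever $m\ge\delta\mu$ and $\mu$ is large enough.
\end{lemma}
\begin{proof}
The function $\bar\gamma(x)=2\gamma(x)-\gamma(2x)$ is positive and, by convexity, decreasing. On rectangles containing $R$, both partial derivatives of $\Psi$ are at most $\bar\gamma(n)$. Hence $\Psi(R\vee T)-\Psi(R)\le r\nu(T)\bar\gamma(n)$. Since $e^{r\bar\gamma(n)}\asymp1/(p\mu)$, the first claim follows from \eqref{eq:crude}.

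For the second, put $j=m/2\le n$, so that $\mu(j)\asymp\mu$. As $r\nu(T)=2j+r-2$, Lemma~\ref{lem:apriori} gives
\[\log w(R,T)\le-2\left(\Gamma(j)-j\bar\gamma(j)\right)+o(\mu),\qquad\Gamma(j)-j\bar\gamma(j)=\int_0^jx|\gamma'(x)|\,dx-j\int_j^{2j}|\gamma'|.\]
By \eqref{eq:monotone}, the first term of this difference is at least $\frac45j^2|\gamma'(j)|$, and the second is at most $4(2^{1/4}-1)j^2|\gamma'(j)|\le0.76j^2|\gamma'(j)|$. So the difference is at least $\frac1{20}\int_0^jx|\gamma'(x)|\,dx\gtrsim\mu$.
\end{proof}

\section{The growth operator}\label{sec:operator}
Let $X$ and $Y$ be the shifts $a\mapsto a+1$ and $b\mapsto b+1$. At the point $(a,b)$, write $D_1=D_{qb}(X)$ and $D_2=D_{qa}(Y)$, and define $D_1^*,D_2^*$ similarly. Set
\begin{equation}\label{eq:L}
L=D_1^2D_2^2-4pD_1D_2D_1^*D_2^*+2p^2D_1^*D_2^*(D_1^*D_2+D_1D_2^*)+(2p^2-4p^3+p^4)(D_1^*D_2^*)^2.
\end{equation}
These are products of polynomials, with coefficients frozen at $(a,b)$. In $LF(a,b)$, the monomial $X^iY^j$ stands for $F(a+i,b+j)$. Note that $L1(R)=e^{-q|\partial R|}$ is the probability that $R$ is blocked.

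\begin{lemma}[Inclusion--exclusion]\label{lem:IE}
Suppose that, for fixed $p$, $F(R)=F(\infty)+O(L1(R))$. Define $\psi_F=LF/L1$ and $\psi_F(\infty)=F(\infty)$. Then, for every rectangle $S$,
\begin{equation}\label{eq:rep}
F(S)=\bbE[\psi_F(\cl S)].
\end{equation}
Moreover, let $R\subset S$ be an $a\times b$ rectangle sharing a corner with $S$. Let $Z\subset\partial S$ be the union of the two buffers of $R$ along the sides which meet at this corner. Then
\begin{equation}\label{eq:Z}
\bbE[\psi_F(\cl S);Z\text{ is empty}]=\left(D_{qb}(X)D_{qa}(Y)F\right)(S).
\end{equation}
\end{lemma}
\begin{proof}
Take any bounded $\psi$ and put $\tilde F(S)=\bbE[\psi(\cl S)]$. The indicator that a buffer is empty is $1-\sum_{j=1}^r\mathbf 1_{O_j}$, where $O_j$ is the event that its first occupied line, counting outwards, is the $j$-th. The indicator that a corner is empty is one minus the indicator that it is infected.

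Expand the product of these expressions over $\partial S$. Each term is a signed indicator of an event $O$. Let $S'$ be the smallest rectangle containing $S$ and the lines and corners selected in $O$. Then $O$ depends only on $A\cap S'$, and $\cl S=\cl{S'}$ on $O$. Hence $\bbE[\psi(\cl S);O]=\bbP(O)\tilde F(S')$.

Now sum over $O$. Each selected corner contributes $-p$. A side with no selected adjacent corner contributes $D$. Any other side moves by at least one step, so the constant term of $D$ is replaced by a shift, which gives $D^*$. Summing over the sets of selected corners yields \eqref{eq:L}. Therefore
\[L\tilde F(S)=\bbE[\psi(\cl S);\partial S\text{ is empty}]=\psi(S)L1(S).\]
Expanding over $Z$ instead of $\partial S$ gives \eqref{eq:Z} for $\psi$ and $\tilde F$.

It remains to prove \eqref{eq:rep}. It holds for constants, so assume $F(\infty)=0$. If $F$ has finite support, take $\psi=\psi_F$. Then $\tilde F$ has finite support and $L\tilde F=LF$. The constant term of $L$ is $1$, so $\tilde F=F$ by downward induction on $\phi$. The general case follows by truncating $F$ and dominated convergence.
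\end{proof}

From now on, when $(a,b)$ is given, functions of one variable are evaluated at $n=(a+b)/2$ unless another argument is shown. Put
\[\varphi_F(i,j)=F(a+i,b+j)e^{-i\gamma(b)-j\gamma(a)}.\]
Then $LF(a,b)$ is obtained by applying \eqref{eq:L} to $\varphi_F$ at $(0,0)$, with $X,Y$ replaced by $e^{\gamma(b)}X,e^{\gamma(a)}Y$. This tilted operator has bounded coefficients. Indeed, by \eqref{eq:Dv},
\begin{equation}\label{eq:star}
\text{the coefficients of }\sqrt p\,D^*_{qx}(e^{\gamma(x)}X)\text{ are }O(\mu(x)^{-1/2}).
\end{equation}

\begin{lemma}[Continuum approximation]\label{lem:Taylor}
Let $\lambda\le1$ satisfy $\varrho(a)+\varrho(b)=O(\lambda^2)$. Assume that $\partial^\alpha\varphi_F=O(B\lambda^{|\alpha|})$ on $[0,2r]^2$ for each multi-index $\alpha$. Put $\bar\varrho=\sqrt{\varrho(a)\varrho(b)}$ and $\bar d=d(qa)^2d(qb)^2$. Then
\[\frac{LF(a,b)}{\bar d}=\left(\partial_1^2\partial_2^2-4\bar\varrho\,\partial_1\partial_2+2\bar\varrho^2\right)\varphi_F(r,r)+O\left(B\lambda^4\left(\sqrt p+\lambda\sqrt{p\mu}+\lambda^2\right)\right).\]
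\end{lemma}
\begin{proof}
Let $z=qx$ with $x\in\{a,b\}$. The operator $D_z(e^gX)/d$ is minus the derivative, averaged against a probability measure on $[0,r]$. Its mean is $1/2$ for $r=1$. For $r=2$, \eqref{eq:Dv} shows that its mean is $1+O(v)=1+O(\sqrt{p\mu})$, and also that
\[\sqrt p\,D_z^*(e^gX)/d=\sqrt{p\varrho(x)/q}\,X+O(\sqrt p)X(1-X).\]
By Taylor's formula, on functions whose derivatives of order $j$ are $O(\lambda^j)$, these two operators act as
\[X^{r/2}\left(-\partial+O(\lambda^2\sqrt{p\mu}+\lambda^3)\right)\qquad\text{and}\qquad X^{r/2}\left(\sqrt{\varrho(x)}+O(\lambda\sqrt p)\right).\]
Insert them in \eqref{eq:L}. The third term, and the contribution of $-4p^3+p^4$, are $O(B\lambda^4\sqrt p)$.
\end{proof}

\section{Test functions}\label{sec:test}
\subsection{Definitions}
Set
\[n_1=n_*-\frac{8\log K}{rq},\qquad n_2=n_*-\frac{2\log K}{rq},\qquad n_3=n_2+\frac1q,\qquad\eta=K(\eps^5+\sqrt p).\]
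By \eqref{eq:scales},
\begin{equation}\label{eq:eta}
\eta=O(\eps^2)\text{ on }[n_0,n_1+1/q],\quad\eps+\eta=O(K^{-1/4})\text{ on }[n_0,n_3],\quad\eta\gtrsim K^{1/4}\eps^2\text{ on }[n_2,\infty).
\end{equation}
Let $\chi(n)\in[0,1]$ equal $1$ for $n\le n_2$ and $0$ for $n\ge n_3$. We use two choices of a function $s(n)\in[-1,1]$. For the supersolution, $s\equiv1$. For the subsolution, $s=-1$ for $n\le n_1$ and $s=1$ for $n\ge n_1+1/q$. We take $\chi$ and $s$ smooth, with derivatives of order $j$ bounded by $O(q^j)$. Define
\begin{gather*}
\zeta_1=\frac{\theta'}{\theta^2},\qquad\zeta_2=\frac{(\log(\theta^2\eps^2))'}{\theta},\qquad\xi=\frac{13+16\sqrt2}{32}\eps^4+\frac{3+2\sqrt2}{4}\zeta_1-\frac{\zeta_2}{8},\\
\vartheta=\theta\left(1-\frac{\eps^2}2+\xi+s\eta\right)+r\gamma'.
\end{gather*}
The quantities $\zeta_1,\zeta_2,\xi,\gamma'/\theta$ are $O(\eps^4)$. Hence, for $K$ large and $n\ge n_0$, the function $\vartheta$ is regular and
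\begin{equation}\label{eq:vartheta}
\vartheta\ge\theta/2,\qquad\vartheta\asymp\theta(1+\eta),\qquad\vartheta\mu\gtrsim\eps^{-4}+K\eps\gtrsim K^{4/5}.
\end{equation}
Our test functions are
\[E(a,b)=\exp\left(\Psi(a,b)-2\int_1^n\vartheta\right),\qquad H=K^{-1/8}\eta\eps^{-2}E,\qquad G=\chi\,\Omega\,E,\]
where
\[\Omega=\exp\left(-\frac{1+\beta}2y^2-\frac{\eps^2}{32}y^4\right),\qquad y=\theta\eps(a-b),\qquad\beta=\frac{\zeta_2}{4\eps^2}-\frac{\eps^2}{16}=O(\eps^2).\]
The function $G$ is an approximate solution of $LG=0$, and $H$ serves to absorb its errors away from the diagonal. Since $\vartheta\to\infty$ as $n\to\infty$, Lemma~\ref{lem:IE} applies to both, with value $0$ at $\infty$. Finally, put $E_*=E(n_*,n_*)$.

\begin{lemma}[Normalisation]\label{lem:norm}
For both choices of $s$, we have $E_*\asymp_Kp^{1-2/r}\Pi^2$.
\end{lemma}
\begin{proof}
Write $l=\log(1/p)$. All the following identities hold up to $O_K(1)$, with integrals over $[1,n_*]$. By \eqref{eq:lambda} and \eqref{eq:scales},
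\[\Gamma(n_*)=\frac{\lambda_1}p,\qquad\int\theta=\frac{\lambda_2}{\sqrt p},\qquad\int\theta\eps^2=\frac{2\lambda_3}{\sqrt[4]p},\qquad\int\theta\eta=0.\]
Since $\theta(1)\asymp\eps(1)\asymp\eps(n_*)\asymp1$ and $\theta(n_*)\asymp p$, we also have
\[\int r\gamma'=\int\theta\zeta_1=-l,\qquad\int\theta\zeta_2=-2l.\]
Next, $g''/k=r+O(e^{-z})$ as $z\to\infty$. As $z\to0$, $zg''/k$ equals $1+O(\sqrt z)$ for $r=1$ and $2/3+O(\sqrt z)$ for $r=2$. Hence
\[\int\theta\eps^4=\frac1{2\kappa}\int_q^{qn_*}\frac{g''}{k}=\frac{c_r}{\kappa}\,l,\qquad c_1=1,\quad c_2=\frac56.\]
Adding up,
\[\log E_*=\frac{2\lambda_1}p-\frac{2\lambda_2}{\sqrt p}+\frac{2\lambda_3}{\sqrt[4]p}+\left(3+\sqrt2-c_r\frac{19\sqrt2-6}{32}\right)l.\]
The last bracket equals $2\lambda_4-1+2/r$.
\end{proof}

\subsection{Derivative estimates}
Throughout the rest of this section $n\ge n_0$, and by symmetry $a\ge b$. Put $u=(a-b)/2$ and
\begin{gather*}
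\Delta=\gamma(a)+\gamma(b)-2\gamma(n)=\int_b^a(u-|x-n|)\gamma''(x)\,dx,\\
\Theta=\Delta+\vartheta,\qquad\bT=\min(1,\Theta),\qquad\sigma=(\vartheta\mu)^{-1/2}=O(K^{-2/5}).
\end{gather*}
By \eqref{eq:scales}, we have $\Delta=\frac1r\log(\mu/\mu(b))+O(1)$. Moreover,
\begin{equation}\label{eq:Delta}
\Delta\asymp\frac{\theta^2u^2}{\mu}\asymp\theta\eps^2y^2\quad\text{if }u\le\frac\mu2,\qquad\quad\Delta\gtrsim\mu(b)P(b)\gtrsim\frac\theta{\eps^4}\quad\text{if }u\ge\frac\mu2.
\end{equation}
For the second bound, restrict the integral to $[b,b+\mu(b)/2]$. Direct differentiation gives $\nabla\log\varphi_E(0,0)=-(\Theta,\Theta)$ and
\begin{equation}\label{eq:second}
\partial_a\partial_b\log E=\gamma'(n)-\vartheta'/2,\qquad\partial_a^2\log E=\gamma'(n)-\gamma'(a)-\vartheta'/2,
\end{equation}
and symmetrically for $\partial_b^2$. Below, $o(1)$ denotes a quantity which is uniformly small when $n_0$ is large and $p$ is small.

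\begin{lemma}[Derivatives of $E$]\label{lem:E}
The following hold on $[0,10]^2$.
\begin{enumerate}
\item[(i)] $\nabla\log\varphi_E=-(\Theta,\Theta)+o(1+\Theta)$.
\item[(ii)] If $\Theta\le1$, then $b\gtrsim\mu$, and $\varrho(a),\varrho(b)$ both equal $\varrho+O(\sigma\Theta^2)$. Moreover, $\partial_1\partial_2\log\varphi_E=\gamma'+O(\sigma\Theta^2)$, and all other derivatives of $\log\varphi_E$ of order $j\ge2$ are $O(\sigma\Theta^j)$.
\end{enumerate}
Both statements also hold for $H$ in place of $E$.
\end{lemma}
\begin{proof}
The second derivatives are $O(P(b)+\vartheta/\mu)$, and $P(b)\lesssim\min(1,e^{r\Delta}/\mu)=o(1+\Theta)$. This proves (i).

If $\Theta\le1$, then $\mu(b)\asymp\mu$. Note that $1/\mu\le\sigma^2\Theta$. Let $f\in\{\gamma',\varrho\}$ and $x\in[b,a+10]$. By \eqref{eq:Delta},
\[|f(x)-f(n)|\lesssim\begin{cases}\theta^2(u+1)/\mu\lesssim\theta\sqrt{\Delta/\mu}+\theta^2/\mu&\text{if }u\le\mu/2,\\P(b)\lesssim\Delta/\mu&\text{if }u\ge\mu/2.\end{cases}\]
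Both bounds are $O(\sigma\Theta^2)$, and so is $\vartheta'$. In particular, $P(b)=O(\Theta^2)$. Now \eqref{eq:second} gives the claim for $j=2$. By regularity, each further derivative gains a factor $O(1/\mu)$.

Finally, the regular factor $\eta\eps^{-2}$ changes logarithmic derivatives of order $j$ by $O(\mu^{-j})$, which is harmless.
\end{proof}

Combining Lemmas~\ref{lem:Taylor} and~\ref{lem:E} when $\Theta\le1$, and using the bounded coefficients otherwise, we obtain the following rough bound:
\begin{equation}\label{eq:rough}
\text{if }\partial^\alpha M=O(B\Theta^{|\alpha|})\text{ on }(a,b)+[0,10]^2\text{ for all }\alpha,\text{ then }L(ME)=O(B\bT^4E).
\end{equation}

\subsection{The action of the operator}
\begin{lemma}[The barrier]\label{lem:H}
If $\Theta\ge2\theta$, then $LH\gtrsim\bT^4H$. If $\Theta\le2\theta$, then
\[LH\ge\theta^4\left(c(\eps^2y^2+\eta)-C\eps^2\right)H.\]
\end{lemma}
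\begin{proof}
For $\Theta\le1$, Lemmas~\ref{lem:Taylor} and~\ref{lem:E}(ii) give
\[\frac{LH}{\bar dH}=\Theta^4-4P\Theta^2+2P^2+O\left(\Theta^4(\sigma+\Theta+\sqrt p)\right).\]
The polynomial factorises as $(\Theta^2-\theta^2)(\Theta^2-(3-2\sqrt2)\theta^2)$. This proves the first claim for $2\theta\le\Theta\le\delta$, where $\delta$ is a small absolute constant.

If $\Theta\le2\theta$, then $\eps$ is small by \eqref{eq:vartheta}, and the error term is $O(\theta^4\eps^2)$. Since $\Theta\ge\theta/2$, the polynomial is $\theta^4(\Theta/\theta-1)$ times a positive factor of order one. Moreover, $\Theta/\theta-1=\Delta/\theta+\eta+O(\eps^2)$, where we use \eqref{eq:eta} if $s\ne1$. By \eqref{eq:Delta}, $\Delta/\theta\asymp\eps^2y^2$, and the second claim follows.

Finally, let $\Theta\ge\delta$. By Lemma~\ref{lem:E}(i), $\varphi_H(i,j)/H=e^{-\Theta(i+j)}+o(1)$. By \eqref{eq:star} with $x=a\ge n_0$, all terms of \eqref{eq:L} except the first contribute $o(H)$. Since $D_z(e^{g-\Theta})\ge1-e^{-\Theta}$, we get $LH/H\ge(1-e^{-\Theta})^4-o(1)$.
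\end{proof}

\begin{lemma}[The ground state]\label{lem:G}
For $n_0\le n\le n_3$,
\[LG=\left(4(\sqrt2-1)\,\bar d\,\theta^4s\chi\Omega+O(K^{-1/4}\bT^4)\right)\eta E.\]
\end{lemma}
\begin{proof}
By \eqref{eq:rough}, freezing $\chi$ at its value at $n$ causes an error $O(\eps^4\bT^4E)$. This error occurs only for $n\ge n_2-2r$, where $\eps^4=O(K^{-3/4}\eta)$. So it suffices to treat $\Omega E$. If $|y|\ge\eps^{-1/2}$, then \eqref{eq:rough} applies to $M=\Omega$ with $B=\eps^5\le\eta/K$, and we are done.

Assume $|y|\le\eps^{-1/2}$. Then $\Theta\asymp\theta$, and Lemma~\ref{lem:Taylor} applies with $\lambda=\theta$ and $B=\Omega E$. Write $\equiv$ for equality up to $O(K^{-1/4}\eta(1+|y|)^C)$. Such errors are acceptable, since they get multiplied by $\Omega\le e^{-y^2/4}$. They absorb $\eps^5$, $\sqrt p$, $\eta\eps$, $\eta^2$ and $u^2/\mu^2\asymp\eps^6y^2$, as well as the relative error in Lemma~\ref{lem:Taylor}. In particular, by symmetry about $n$,
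\[\bar\varrho/\theta^2\equiv\varrho/\theta^2,\qquad\Delta/\theta\equiv\eps^2y^2/2.\]

Let $l_\alpha=\theta^{-|\alpha|}\partial^\alpha\log\varphi_{\Omega E}(r,r)$, and put
\[m_0=1+\frac{\eps^2}2(y^2-1)+\xi+s\eta+\frac{\zeta_2}4y^2,\quad m_1=\eps(1+\beta)y+\frac{\eps^3}8y^3,\quad t=\eps^2(1+\beta)+\frac38\eps^4y^2.\]
We have $\partial_ay=\theta(\eps+\zeta_2y/4)$, $\partial_by=\theta(-\eps+\zeta_2y/4)$ and $\gamma''u=\theta^2\eps^3y$. Together with \eqref{eq:second}, these give
\begin{align*}
l_1&\equiv-(m_0+m_1),&l_2&\equiv-(m_0-m_1),\\
l_{11}&\equiv-t-\zeta_1/2-\eps^3y,&l_{22}&\equiv-t-\zeta_1/2+\eps^3y,\\
\tilde l:=l_{12}-\bar\varrho/\theta^2&\equiv-1/\kappa+t-\zeta_1/2,&l_{112}&\equiv l_{122}\equiv\eps^4,\qquad l_{1122}\equiv0.
\end{align*}
In the first line, the term $r\gamma'$ of $\vartheta$ cancels the effect of moving from $(0,0)$ to $(r,r)$.

Since $\varphi_{\Omega E}(r,r)=(1+O(\theta))\Omega E$, it remains to show that
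\[N:=(l_1^2+l_{11})(l_2^2+l_{22})+4l_1l_2\tilde l+2\tilde l^2+2l_{112}l_2+2l_{122}l_1+l_{1122}\equiv4(\sqrt2-1)s\eta.\]
Put $W=m_0^2-m_1^2-1+t$. On expanding, the terms in $y^4$ cancel, and so do those in $y^2$ by the choice of $\beta$. This leaves
\[W\equiv\frac3{16}\eps^4+\frac{\zeta_2}4+2\xi+2s\eta=(1+\sqrt2)\eps^4+\frac{3+2\sqrt2}2\zeta_1+2s\eta.\]
Using $l_1l_2\equiv1+W-t$ and $tm_1^2\equiv\eps^3ym_0m_1$, we find
\begin{align*}
l_1^2l_2^2&\equiv1+2W-2t+t^2,&l_{11}l_2^2+l_{22}l_1^2&\equiv-2t+2t^2-\zeta_1,\\
4l_1l_2\tilde l&\equiv-\tfrac4\kappa(1+W-t)+4t-4t^2-2\zeta_1,&2\tilde l^2&\equiv\tfrac2{\kappa^2}-\tfrac4\kappa t+2t^2+\tfrac2\kappa\zeta_1,
\end{align*}
and $l_{11}l_{22}\equiv t^2\equiv\eps^4$. As $\kappa^2-4\kappa+2=0$, we conclude that
\[N\equiv\left(2-\tfrac4\kappa\right)W-2\eps^4-\left(3-\tfrac2\kappa\right)\zeta_1=2(\sqrt2-1)W-2\eps^4-(1+\sqrt2)\zeta_1\equiv4(\sqrt2-1)s\eta.\qedhere\]
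\end{proof}

\subsection{Sub- and supersolutions}
By Lemma~\ref{lem:H} and \eqref{eq:eta}, we have $LH\ge0$ for $n\ge n_2$. Moreover, there is an absolute constant $y_0$ such that, for $n_0\le n\le n_3$,
\begin{equation}\label{eq:cases}
\frac{LH}{\bT^4\eta E}\ge\begin{cases}-CK^{-1/8}&\text{always},\\cK^{-1/8}&\text{if }|y|\ge y_0,\\cK^{1/8}&\text{if }n\ge n_2.\end{cases}
\end{equation}
For $|y|\le y_0$ we have $\Omega\asymp1$ and $\bT\asymp\theta$.

\begin{proposition}[Subsolution]\label{prop:sub}
With the second choice of $s$, the function $F=(G-H)/E_*$ satisfies the following for $n\ge n_0$. We have $\psi_F=O_K(1)$ if $n_1\le n\le n_2$ and $|a-b|\le1/q$, and $\psi_F\le0$ otherwise.
\end{proposition}
\begin{proof}
Compare Lemma~\ref{lem:G} with \eqref{eq:cases}. If $n\le n_1$, then $s=-1$. In this case the main term of $LG$ dominates for $|y|\le y_0$, and $LH$ dominates the error term for $|y|\ge y_0$. If $n\ge n_2$, or if $|y|\ge\log K$, then $LH\ge LG$ as well. In the remaining case $|a-b|\lesssim\mu\eps^3\log K$, so $|a-b|\le1/q$.

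Whenever $n_1\le n\le n_2$ and $|a-b|\le1/q$, we have $\Theta\asymp_Kp$, $E\asymp_KE_*$ and $L1\asymp_Kp^4$. Hence \eqref{eq:rough} gives $\psi_F=O_K(1)$.
\end{proof}

\begin{proposition}[Supersolution]\label{prop:super}
Let $s\equiv1$ and $F=C_K(G+H)/E_*+1-\chi$, with $C_K$ a large enough constant. Then $\psi_F\ge1$ for $n\ge n_3$ and at $\infty$. For every rectangle $R$ with $n_0\le n(R)\le n_3$ and every $S\supset R$,
\begin{align}
LF(R)&\gtrsim_K\bT^4\eps^5E(R)/E_*,\label{eq:slack}\\
0\le F(S)&\lesssim_Ke^{\Psi(S)-\Psi(R)}E(R)/E_*.\label{eq:size}
\end{align}
If moreover $\Theta\le1$ at $R$, then $\partial^\alpha\varphi_F=O_K(\Theta^{|\alpha|}E(R)/E_*)$ on $[0,10]^2$.
\end{proposition}
\begin{proof}
The same comparison gives $L(G+H)\gtrsim K^{-1/8}\bT^4\eta E$ for $n_0\le n\le n_3$, and $L(G+H)\ge0$ for larger $n$. The function $L(1-\chi)$ vanishes for $n\le n_2-2r$ and equals $L1$ for $n\ge n_3$.

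For $n_2-10\le n\le n_3$, we have $\eta\asymp_K1$ and $E\gtrsim_KE_*$. Also $\gamma(a)+\gamma(b)=\Delta+2\gamma(n)=O_K(\Theta)$. So $\partial^\alpha\varphi_{1-\chi}=O_K(\Theta^{|\alpha|})$ if $\Theta\le1$, and in all cases $L(1-\chi)=O_K(\bT^4)$. This proves \eqref{eq:slack} for large $C_K$. With Lemma~\ref{lem:E}, it also proves the derivative bounds.

For $n(S)\le n_3$, \eqref{eq:size} follows from $F\lesssim_KE/E_*$ and $\vartheta\ge0$. For larger $S$, note that $He^{-\Psi}$ is decreasing in $n$ by \eqref{eq:vartheta}, and that $\Psi(S)\ge\Psi(n_3,n_3)$ and $E(n_3,n_3)\asymp_KE_*$.
\end{proof}

\section{Nucleation}\label{sec:nucleation}
From now on constants may depend on $K$. After Lemma~\ref{lem:escape} they may also depend on $n_0$. We call a site $x$ a \emph{nucleus} if $x\in A$ and $\phi(\cl{\{x\}})\ge p^{-3}$. This is an increasing event, which depends only on sites within distance $p^{-3}+r$ of $x$.

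\subsection{Upper bound}
Call a rectangle $T$ \emph{admissible} for $R$ if it is within distance $r$ of $R$, we have $3\le\phi(T)\le\phi(R)$, and $R\vee T$ is both wider and taller than $R$. Such a rectangle lies near a corner of $R$, so there are $O(m^3)$ of them with $\phi(T)=m$.

We say, recursively, that $S$ \emph{escapes} if $R=\cl S$ satisfies one of the following:
\begin{itemize}
\item $\phi(R)\ge2n_3$;
\item some $T$ admissible for $R$ is filled by $A\setminus(R\cup\partial R)$, and $R\vee T$ escapes.
\end{itemize}
This event depends only on $A\setminus S$.

\begin{lemma}[Finding a seed]\label{lem:seed}
Every internally filled rectangle $Q$ with $\phi(Q)\ge2n_3$ contains an internally filled rectangle $S$ which escapes and satisfies $2n_0\le\phi(S)\le4n_0$.
\end{lemma}
\begin{proof}
Iterating Lemma~\ref{lem:rect} gives internally filled rectangles $S=Q_0\subset\dots\subset Q_j=Q$ with $2n_0\le\phi(S)\le4n_0$ and $Q_{i+1}=Q_i\vee T_i$. Here $T_i$ is internally filled, lies within distance $r$ of $Q_i$, and has $\phi(T_i)\le\phi(Q_i)$. It suffices to show that each blocked $R\supset S$ with $\phi(R)<2n_3$ has an admissible rectangle filled by $A\setminus(R\cup\partial R)$.

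Choose $i$ with $Q_i\subset R$ and $T_i\not\subset R$. Consider the rectangles forming the closure of $(A\cap T_i)\setminus R$. If they were all at distance more than $r$ from $R$, their union with $R$ would be stable and would contain $T_i$. This is impossible, since $T_i$ is connected, within distance $r$ of $R$, and not contained in $R$. So one of them, $T\subset T_i$, is within distance $r$ of $R$.

As $R$ is blocked, $T$ is filled by $A\setminus(R\cup\partial R)$ and is not a single site. Suppose $R\vee T$ were not wider than $R$. Then the infections filling $T$ would lie in the two half-strips above and below $R\cup\partial R$. Their union is stable and at distance more than $r$ from $R$, a contradiction. The same argument applies to the height.
\end{proof}

\begin{lemma}[Non-local growth]\label{lem:escape}
Let $F$ be as in Proposition~\ref{prop:super}. If $n(S)\ge n_0$, then $\bbP(S\text{ escapes})\le F(S)$.
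\end{lemma}
\begin{proof}
Let $\pi(R)$ be the probability that $R$ escapes, given that it is blocked, and set $\pi(\infty)=1$. Let $Z\subset\partial S$. The event that $Z$ is empty and $\cl S=R$ is the intersection of $\{R\text{ is blocked}\}$ with an event depending on $A\cap R$. Therefore
\begin{equation}\label{eq:Markov}
\bbP(Z\text{ is empty},\ S\text{ escapes})=\bbE[\pi(\cl S);Z\text{ is empty}].
\end{equation}
By \eqref{eq:rep}, it suffices to prove $\pi(R)\le\psi_F(R)$ for $n(R)\ge n_0$. This is clear for $n(R)\ge n_3$, and we proceed by downward induction on $\phi(R)$.

Let $R$ be an $a\times b$ rectangle with $n_0\le n<n_3$. For each admissible $T$, put $S=R\vee T$ and choose some $Z\subset\partial R\setminus S$. The set $S\cap\partial R$ has at least $a+b=2n$ sites. By independence, \eqref{eq:Markov} and the induction hypothesis,
\begin{equation}\label{eq:union}
\pi(R)L1(R)\le e^{-2qn}\sum_T\bbP(\cI(T))\,\bbE[\psi_F(\cl S);Z\text{ is empty}].
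\end{equation}

If $\phi(T)>8$ or $\Theta>1$, take $Z=\varnothing$. By \eqref{eq:size}, the summand is then $O(w(R,T)E(R)/E_*)$.

Otherwise $\min(a,b)\gtrsim\mu$ is large, so $R$ and $S$ share a corner. Take $Z$ as in \eqref{eq:Z}. After tilting, each of the two factors in \eqref{eq:Z} is an averaged derivative. Also $\nabla\Psi=(\gamma(b),\gamma(a))+O(1)$ near $(a,b)$. So the derivative bounds of Proposition~\ref{prop:super} show that the summand is $O(\Theta^2w(R,T)E(R)/E_*)$.

By Lemma~\ref{lem:merge}, the sum of $w(R,T)$ over $\phi(T)\le8$ is $O(\mu^{-2})$, because $\lceil\nu(T)\rceil\ge2$. The sum over $\phi(T)>8$ is $O(\mu^{-4})$, and $\mu^{-4}\lesssim\mu^{-2}\bT^2$. Thus \eqref{eq:union} is $O(e^{-2qn}\mu^{-2}\bT^2E(R)/E_*)$. Dividing by \eqref{eq:slack} and using \eqref{eq:scales}, we get
\[\frac{\pi(R)}{\psi_F(R)}\lesssim\frac{e^{-2qn}}{\mu^2\theta^2\eps^5}\asymp e^{-2qn}\eps^3\lesssim\mu^{-3/8}.\]
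This is at most $1$ for $n_0$ large and $p$ small.
\end{proof}

By \eqref{eq:size}, every $S$ with $n(S)\ge n_0$ therefore satisfies
\begin{equation}\label{eq:escape}
\bbP(S\text{ escapes})\lesssim e^{\Psi(S)}/E_*.
\end{equation}
If $\phi(S)\le4n_0$, then $\bbP(\cI(S))\lesssim p^{\nu(S)}$ and $e^{\Psi(S)}\asymp p^{-\phi(S)/r}$. By Lemma~\ref{lem:norm}, such a rectangle is internally filled and escapes with probability $O(\Pi^{-2})$. Local growth from a nucleus passes through such a rectangle. Together with Lemma~\ref{lem:seed}, a union bound gives the following.

\begin{proposition}[Droplet density]\label{prop:upper}
A given site is a nucleus with probability $O(\Pi^{-2})$. A given $\ell\times\ell$ square contains an internally filled rectangle with $\phi\ge2n_3$ with probability $O(\ell^2\Pi^{-2})$.
\end{proposition}

\subsection{Lower bound}
\begin{proposition}[Density of nuclei]\label{prop:lower}
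A given site is a nucleus with probability at least $c\Pi^{-2}$.
\end{proposition}
\begin{proof}
Let $S$ be a square of side $n_0$ with corner $x$. With probability $p^{\nu(S)}$, two sides through $x$ (for $r=1$) or the diagonal through $x$ (for $r=2$) are infected. Then $x\in A$ and $\cl{\{x\}}=\cl S$.

Call a finite rectangle \emph{large} if both of its sides are at least $n_1-1/q$. By \eqref{eq:rep} and Proposition~\ref{prop:sub},
\[\bbP(\cl S\text{ is large})\gtrsim(G-H)(n_0,n_0)/E_*\gtrsim p^{-\phi(S)/r}/E_*.\]
By Lemma~\ref{lem:norm}, it remains to show that $\bbP(\cl S=\infty)\gtrsim\bbP(\cl S\text{ is large})$.

Starting from $S$, repeatedly reveal the set $\partial R$ around the current rectangle $R$, and enlarge $R$ to contain all infections found there. If $\cl S$ is large, this exploration reaches a large rectangle. Stop at the first one, $R$. By symmetry, assume that its last step moved the right side. All revealed sites are within distance $r$ of $R$, and strictly to the left of the column at distance $r$ to the right of $R$.

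Put $M=\lceil1/q\rceil$ and require the following, each time along the relevant side of the current rectangle.
\begin{enumerate}
\item The column at distance $r$ to the right is occupied, and the next $M$ columns are traversable.
\item Each of the $r$ rows above and the $r$ rows below is occupied within these $M$ columns.
\item The next $M$ rows above are traversable, and each of the $r$ columns to the left is occupied within these $M$ rows.
\end{enumerate}
These events concern disjoint unrevealed sets. By \eqref{eq:trav} they have probability at least $c$, since $\gamma(n_1-1/q)=O(q)$. They produce a large rectangle containing every site used so far.

Now add traversable strips of $M$ lines alternately in the two directions. By \eqref{eq:trav}, the $j$-th strip is traversable with probability at least $\exp(-Ce^{-cj})$. So growth continues forever with probability at least $c$.
\end{proof}

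\subsection{Second moment}
\begin{proposition}[Nuclei do not cluster]\label{prop:second}
The number $N$ of nuclei in a finite set $B$ satisfies $\operatorname{Var}N\lesssim|B|\Pi^{-2}$. Consequently, $\bbP(N>0)\ge|B|/(|B|+C\Pi^2)$.
\end{proposition}
\begin{proof}
It suffices to bound $\sum_{x'}\bbP(x\text{ and }x'\text{ are nuclei})$ by $O(\Pi^{-2})$, where $x'$ ranges over the sites within distance $3p^{-3}$ of a fixed $x$. The sites within distance $5n_0$ are covered by Proposition~\ref{prop:upper}.

For the others, run local growth from $x$ and $x'$, always adding one infection to the rectangle with smaller $\phi$. Stop when the two rectangles are within distance $r$, or when one has $\phi\ge2n_*$. Call them $R$ and $T$, so that $\phi(R)-r\le\phi(T)\le\phi(R)$. They were at distance more than $r$ before the last step, so $\cI(R)$ and $\cI(T)$ occur disjointly.

If $\phi(R)\ge2n_*$, the BK inequality and Lemma~\ref{lem:apriori} bound the total contribution by $e^{-(4\lambda_1-o(1))/p}=o(\Pi^{-2})$.

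Otherwise $n=n(R)\ge n_0$, and $R\vee T$ escapes, which depends only on sites outside $R\vee T$. By the BK inequality, \eqref{eq:escape} and Lemmas~\ref{lem:apriori} and~\ref{lem:merge}, the probability for given $R,T$ is at most
\[C\,\bbP(\cI(R))e^{\Psi(R)}w(R,T)/E_*\lesssim e^{-c\mu(n)}\Pi^{-2}.\]
For each $n$ there are $n^{O(1)}$ choices of $(x',R,T)$, and $\sum_{n\le n_*}n^{O(1)}e^{-c\mu(n)}=O(1)$. The last claim follows from Proposition~\ref{prop:lower} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{th:box}}
The upper bound is contained in Proposition~\ref{prop:upper}. The lower bound follows from the next statement.

\begin{proposition}[Filling a square]\label{prop:fill}
Let $p^{-6}\le\ell\le e^{2/p}$. With probability at least $(1-o(1))\ell^2/(\ell^2+C\Pi^2)$, the local dynamics started from some site of an $\ell\times\ell$ square $B$ fills $B$ within $C\ell/p$ steps, using only $A\cap B$.
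\end{proposition}
\begin{proof}
Let $M=\lfloor p^{-3}/2\rfloor$. Call an $M\times M$ square \emph{fast} if, whenever the $M$ sites adjacent to any one of its sides are active, it becomes entirely active within $CM/p$ steps.

Suppose the row below the square, numbered $0$, is active. Fix a column $x_0$ of the square, and let $(x_j,j)$ be the infection in row $j$ of the square closest to column $x_{j-1}$. Put $t_j=\sum_{i\le j}(1+|x_i-x_{i-1}|)$. By induction, each site $(x,j)$ is active by time $t_j+|x-x_j|$. Given the previous rows, row $j$ is occupied and $|x_j-x_{j-1}|\ge i$ with probability at most $e^{-qi}$. By the Chernoff bound, a square is fast with probability at least $1-e^{-c/p^2}$. So all $M\times M$ squares in $B$ are fast with probability $1-o(1)$.

By the Harris inequality and Proposition~\ref{prop:second}, with the claimed probability there is in addition a nucleus at distance at least $2p^{-3}$ from the boundary of $B$. It activates a segment of $M$ sites within $O(p^{-6})$ steps. Every site of $B$ is then reached through $O(\ell/M)$ fast squares.
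\end{proof}

\section{Infection time}\label{sec:time}
\subsection{Upper bounds}
Proposition~\ref{prop:fill}, with $\ell$ a large multiple of $\Pi$, shows that $p\tl/\Pi$ is tight.

For $\tau$, tile the lattice with blocks of side $\ell=\lceil C'\Pi/\sqrt{\log(1/p)}\rceil$. Independently, each block fills itself by time $C\ell/p$ with probability at least $p'=cC'^2/\log(1/p)$. Three fully infected blocks of a $2\times2$ array infect the fourth within $2\ell$ steps. Thus the blocks dominate a Frob\"ose process with parameter $p'$. Its infection time is at most $e^{C/p'}$ with high probability, by \cite{AL} (see also \cite[Section 1.1]{HT}). For large $C'$ this is at most $p^{-1/2}$. Hence $\tau=O(\ell/p)$ with high probability, which is the upper bound in Theorem~\ref{th:main}.

\subsection{A speed limit}
A \emph{path} is a sequence of sites in which each step changes each coordinate by at most one. It is \emph{assisted} if there is a family of disjoint internally filled rectangles with $\phi<2n_3$ such that every downward step starts within distance one of a member of the family.

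By \eqref{eq:crude} and Lemma~\ref{lem:apriori}, for a small constant $\delta>0$ and any site $x$,
\begin{equation}\label{eq:islands}
\sum_{T:\,\phi(T)\le\delta/p}e^{\phi(T)}\bbP(\cI(T))=O(p),\qquad\sum_{T:\,\delta/p<\phi(T)<2n_3}\bbP(\cI(T))\le e^{-c/p},
\end{equation}
where $T$ ranges over rectangles within distance one of $x$. We call the rectangles in the first sum \emph{small}.

\begin{lemma}[Speed limit]\label{lem:speed}
There exists $c_0>0$ such that the following holds for $e^{1/(4p)}\le\ell\le e^{2/p}$ and $t=c_0\ell/p$. With high probability, no assisted path in $[-2t,2t]^2$ with at most $t$ steps ends $\ell$ or more rows below its start.
\end{lemma}
\begin{proof}
Consider such a path. Let $x_1$ be the start of its first step going below the initial row. Given $x_i$, let $T_i$ be a rectangle of the family within distance one of $x_i$, and let $b_i$ be the height of its bottom row. Let $x_{i+1}$ be the start of the first step going below height $b_i-2$, if there is one. Then $x_{i+1}$ has height exactly $b_i-2$, and $b_{i+1}<b_i$. So the $T_i$ are distinct, hence disjoint. Each accounts for a descent of at most $\phi(T_i)+1$, so $\sum_i\phi(T_i)\ge\ell/2$. The horizontal displacements between successive $x_i$ total at most $t$.

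Suppose the small $T_i$ contribute at least $\ell/4$ to this sum. By \eqref{eq:islands} and an exponentially weighted union bound, for any $B>0$ this has probability at most
\[Ct^2e^{-\ell/4+Bpt}\sum_{j\ge1}Cp\left(Cp\sum_{i\in\mathbb Z}e^{-Bp|i|}\right)^{j-1}.\]
Choose the constant $B$ so that the bracket is at most $1/2$, and put $c_0=1/(8B)$. The bound is then $o(1)$.

Otherwise, at least $j=\lceil\ell/(8n_3)\rceil$ of the $T_i$ are not small. There are at most $Ct^2(Ct/j)^{2j}$ choices for the first $j$ corresponding points $x_i$, and $t/j\le p^{-3}$. By \eqref{eq:islands}, the probability is at most $Ct^2(Cp^{-6}e^{-c/p})^j=o(1)$.
\end{proof}

By symmetry, the lemma holds in all four directions. Also, by \eqref{eq:islands}, with high probability
\begin{equation}\label{eq:origin}
\text{the origin lies in no internally filled rectangle with }\phi<2n_3.
\end{equation}

\subsection{The lower bound in Theorem~\ref{th:main}}
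Let $\ell=\lfloor c'\Pi/\sqrt{\log(1/p)}\rfloor$ with $c'$ small, and let $t=c_0\ell/p$. We show that $\tau>t$ with high probability. For this we may delete all infections outside $[-t,t]^2$.

\medskip\noindent\textbf{Step 1} (Covering the droplets). Tile the lattice with blocks of side $\ell$. Call a block \emph{bad} if it contains the bottom-left corner of an internally filled rectangle with $2n_3\le\phi\le4n_3$. By Proposition~\ref{prop:upper}, this has probability at most $p'=Cc'^2/\log(1/p)$. The blocks split into four classes, in each of which these events are independent. So a given square of side $O(j\ell)$ contains $j$ bad blocks with probability at most $4(Cjp')^{j/4}$. For small $c'$, we have $Cjp'\le e^{-12}$ whenever $j\le2\log(1/p)$.

Replace each bad block by the concentric square of side $3\ell$. Then repeatedly merge two rectangles at $\ell^\infty$-distance at most $3\ell$ into their bounding rectangle. A rectangle formed from $j$ bad blocks has sides at most $6j\ell$.

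If some rectangle is formed from at least $\log(1/p)$ bad blocks, then one is formed from between $\log(1/p)$ and $2\log(1/p)$ of them. There are $O(p^{-2})$ relevant blocks, so this has probability $o(1)$. The probability that a rectangle formed from fewer bad blocks is within $\ell^\infty$-distance $3\ell$ of the origin is at most $\sum_{j\le\log(1/p)}4(Cjp')^{j/4}=o(1)$.

Thus, with high probability, the final rectangles are at $\ell^\infty$-distance more than $3\ell$ from each other and from the origin. Let $U$ be their union. Call the rectangles forming the closure of $A\setminus U$ \emph{islands}. By Lemma~\ref{lem:rect} and the definition of $U$, each island has $\phi<2n_3$.

\medskip\noindent\textbf{Step 2} (Tracing infections back). Start the dynamics with $U$ and all islands infected, which can only decrease $\tau$. Let $x$ be a site infected at a positive time. It has a previously infected neighbour $x'$ which is not the one below it. If $x'$ is in no island, step from $x$ to $x'$.

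Otherwise $x$ is adjacent to an island $T$. The two or three sites infecting $x$ are not all in $T$, since $T$ is stable. So they include a site outside $T$ within distance $r$ of $T$. This site is in no island, and we step to it.

Iterating, we obtain an assisted path from $x$ to $U$ which avoids the islands and has strictly decreasing infection times. The same construction works in each of the four directions.

Suppose $\tau\le t$. By \eqref{eq:origin}, the origin is in no island. Consider the first time at which a site $x$ outside the islands and at $\ell^\infty$-distance more than $\ell$ from $U$ is infected. Then $x$ is at $\ell^\infty$-distance $\ell+1$ from one of the rectangles $Q$ forming $U$. By symmetry, assume that it is $\ell+1$ rows above $Q$. After its first step, the path from $x$ stays within $\ell^\infty$-distance $\ell$ of $U$, so it ends in $Q$. It has at most $t$ steps and descends more than $\ell$ rows. By Lemma~\ref{lem:speed} this has probability $o(1)$, which completes the proof of Theorem~\ref{th:main}.\qed

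\subsection{The lower bound in Theorem~\ref{th:local}}
Fix $\alpha>0$, and let $\ell=\alpha\Pi$ and $t=c_0\ell/p$. Assume \eqref{eq:origin}, and suppose that the local dynamics started from $x$ infects the origin by time $t$.

Active sites stay in $\cl{\{x\}}$. So, if $\|x\|_\infty\le\ell$, local growth from $x$ produces an internally filled rectangle with $\phi\ge2n_3$ inside $[-2\ell,2\ell]^2$. By Proposition~\ref{prop:upper}, this has probability $O(\alpha^2)$.

Otherwise we may assume that $x$ is more than $\ell$ rows below the origin. Each active site other than $x$ has a neighbour which was active earlier. If it is not within distance one of $A$, it has two such neighbours, one of which is not below it. This gives a path from the origin to $x$ with at most $t$ steps, assisted by the single sites of $A$. By Lemma~\ref{lem:speed}, this has probability $o(1)$.

Hence $\bbP(\tl\le c_0\alpha\Pi/p)\le C\alpha^2+o(1)$, which completes the proof.\qed

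\section{Outlook}\label{sec:outlook}
\subsection{Numerics}
The Frob\"ose constants can be checked against the exact computations in \cite[Table 2]{HT}, which list half the logarithm of the inverse local droplet density for $p=2^{-j}$ (see also \cite{HT2}). Subtracting $\lambda_1/p-\lambda_2/\sqrt p+\lambda_3/\sqrt[4]p$ from the entries for $j=13,\dots,17$ leaves
\[13.111,\quad14.048,\quad14.990,\quad15.936,\quad16.885.\]
The successive slopes against $\log(1/p)$ are $1.352$, $1.359$, $1.365$ and $1.369$, consistent with the limit $\lambda_4\approx1.381$. The apparent exponent $1/5$ thus comes from the sum of a term of order $p^{-1/4}$ and a logarithmic term of comparable size. These data play no role in the proofs.

\subsection{The remaining constant}
We have not shown that $\tau p\sqrt{\log(1/p)}/\Pi$ converges. We expect that it converges in probability to a constant, and that $I(x\Pi,p)\to1-e^{-cx^2}$ for some $c>0$. These constants should depend on growth at bounded sizes and at sizes close to $n_*$, where $\eps$ is not small and our expansion gives only bounds.

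\end{document}
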